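# Rational self-maps of projective surfaces: the finiteness of periodic curves

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f$ be a dominant rational self-map of a projective surface in characteristic zero whose two dynamical degrees are different. We prove that $f$ has infinitely many periodic curves if and only if an iterate of $f$ lifts to a generically finite cover on which it preserves a fibration. Nothing is assumed about the indeterminacy of $f$, or about the degrees and periods of the curves. When the topological degree is the larger one and $f$ preserves no web, we also show that the degrees of the images of every wandering curve grow at the rate of the first dynamical degree.

**Contents**

1. Introduction
2. Preliminaries
3. Criteria for an invariant web
4. Invariant measures; proofs of Theorems 1.1 and 1.5 and Corollary 1.3

## 1. Introduction

Throughout, the ground field $k$ is algebraically closed of characteristic zero, and curves are irreducible. Let $f\colon X\dashrightarrow X$ be a dominant rational self-map of a smooth projective surface with an ample divisor $H$. Its dynamical degrees are
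$$\lambda_1=\lim_{n\to\infty}\big((f^n)^*H\cdot H\big)^{1/n},\qquad \lambda_2=\deg f .$$
For a curve $C$, let $f^n(C)$ be the closure of the image of its generic point. The curve is *periodic* if $f^n(C)=C$ for some $n\ge1$.

A *cover* of $(X,f)$ is a rational self-map $f'$ of a surface $X'$, together with a dominant map $p\colon X'\dashrightarrow X$ such that $p\circ f'=f^n\circ p$ for some $n\ge 1$. We call $f$ *virtually fibred* if some cover preserves a fibration over a curve. We say that $f$ *preserves a web* if some cover preserves an algebraic foliation. Our main result is the following.

**Theorem 1.1.** *Let $f\colon X\dashrightarrow X$ be a dominant rational self-map of a smooth projective surface with $\lambda_1\ne\lambda_2$. Then $f$ has infinitely many periodic curves if and only if it is virtually fibred.*

**Remark 1.2.** Let $g$ be an endomorphism of $\mathbb P^1$ of degree at least two. The graphs of the iterates of $g$ are invariant under $g\times g$. So periodic curves need not have bounded degree, and need not be fibres of an invariant fibration. The symmetric square of $g$ is an endomorphism of $\mathbb P^2$ for which a fibration appears on the double cover $\mathbb P^1\times\mathbb P^1$.

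Part (1) of the next result applies, for instance, to the maps with transcendental $\lambda_1$ in [BDJ20]. Part (2) also uses the structure theorem for surface endomorphisms in [JXZ23].

**Corollary 1.3.**

1. *A dominant rational self-map of a surface has only finitely many periodic curves if $\lambda_1^n\notin\mathbb Z$ for all $n\geq 1$.*
2. *A surjective endomorphism of a (possibly singular) projective surface with infinitely many periodic curves is virtually fibred.*

By the theorem of Darboux and Jouanolou, a foliation on a surface with infinitely many algebraic leaves is a fibration. Our motivation is the analogous problem for maps.

**Question 1.4.** Is every dominant rational self-map of a surface with infinitely many periodic curves virtually fibred?

The birational case is known (cf. Remark 1.6). The results above thus answer Question 1.4 except when $\lambda_1=\lambda_2>1$ and $f$ is not a morphism. We do not treat that case.

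Our method also applies to curves that are not periodic. One has $f^n_*C=\deg(f^n|_C)\,f^n(C)$. The problem of separating these two factors was raised, for surjective endomorphisms, by Saleh and Yap (cf. [SY26, Question 1.14]).

**Theorem 1.5.** *Assume that $\lambda_1<\lambda_2$ and that $f$ preserves no web. Let $C$ be a curve such that the $f^n(C)$, $n\ge0$, are pairwise distinct curves. Then*
$$\lim_{n\to\infty}\big(H\cdot f^n(C)\big)^{1/n}=\lambda_1,\qquad \lim_{n\to\infty}\deg(f^n|_C)^{1/n}=1 .$$

**Ingredients of the proof.** The main case is $\lambda_1<\lambda_2$. The curves converge to nef classes $\gamma$ in the Picard–Manin space of the algebraic closure of $k(X)$. If they satisfy no differential equation, Demailly's jet differentials show that fibre products of iterates of $f$ have canonical degree at most zero against $\gamma$. Serre's Jordan theorem for the Cremona group then turns a branching of the backward orbits of the curves into a symmetry of the tower of iterated preimages. A compactness argument shows that such a symmetry generates an infinite group acting on a single cover of $X$. This gives an invariant foliation, and the classification of Favre and Pereira finishes the proof.

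**Remark 1.6.** We list the earlier work closest to ours.

1. Cantat [Can10] proved that a rational self-map with infinitely many *totally* invariant hypersurfaces has a non-constant invariant rational function; see also Bell, Rogalski and Sierra [BRS10]. This answers Question 1.4 for birational maps.
2. Periodic curves of split maps of $\mathbb P^1\times\mathbb P^1$ are described by Medvedev and Scanlon [MS14] and by Pakovich [Pak19].
3. Fakhruddin [Fak14] showed that the generic endomorphism of $\mathbb P^2$ has no periodic curve.
4. Xie [Xie23, Theorem 6.2] answered Question 1.4 for regular polynomial endomorphisms of the plane, under a condition on the map induced on the line at infinity.
5. Zhong [Zho25] treated all regular polynomial endomorphisms, assuming that the periodic curves have bounded degree.
6. The case $\lambda_1>\lambda_2$ of Theorem 1.1 is a short consequence of the kind of inequality used by Matsuzawa and Wang [MW24] and by Xie [Xie24]; see Lemma 4.4.

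## 2. Preliminaries

The map $f$ and any countable set of curves are defined over a countable algebraically closed field. Being virtually fibred and preserving a web are insensitive to extensions of algebraically closed fields. We therefore assume that $k$ is a countable subfield of $\mathbb C$.

**Notation and Terminology.** Fields denoted $L,L',M$, etc. are subfields of $\overline F$ of transcendence degree two over $k$.

| Symbol | Meaning |
|---|---|
| $d$, $a_n$ | $\deg f$, and $(f^n)^*H\cdot H$ |
| $F$, $\overline F$ | $k(X)$, and an algebraic closure |
| $\sigma$ | a fixed automorphism of $\overline F$ extending $f^*$ |
| $F_n$, $F_\infty$ | $\sigma^{-n}F$ for $n\in\mathbb Z$, and the union of this increasing chain |
| $G_n$ | $\operatorname{Gal}(\overline F/F_n)$, for $n\in\mathbb Z\cup\{\infty\}$ |
| $\mathcal G$ | $\bigcup_n G_n$, a group normalised by $\sigma$ |
| $\Omega$ | the $\overline F$-plane $\Omega_{\overline F/k}$ |
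| $J_r(X)$ | the variety of $r$-jets of smooth unparametrised curves in $X$, of dimension $r+2$ |

**2.1 (Models and classes).** A *model* is a smooth projective surface $Y$ with an embedding $k(Y)\subset\overline F$. It is a model *in* $L$ if $k(Y)\subset L$. Models form a countable directed set under domination, and $\operatorname{Aut}(\overline F/k)$ acts on this set. Put $X_n=\sigma^{-n}X$ and $H_n=\sigma^{-n}H$. Each map $X_{n+1}\dashrightarrow X_n$ is a copy of $f$.

Let $N$ be the direct limit of the real Néron–Severi spaces of all models. Write $D\le D'$ if $D'-D$ is pseudo-effective. Thus $K_Y\le K_{Y'}$ when $Y'$ dominates $Y$.

On a model $Y$ dominating $X$, we divide intersection numbers of classes by $[k(Y):F]$. This defines a form on $N$. The group $\mathcal G$ preserves it, and $\sigma$ multiplies it by $d$. By the Hodge index theorem,
$$\|D\|^2=2(D\cdot H)^2/H^2-D^2$$
is positive definite. The completion $\mathcal H$ of $N$ is a separable Hilbert space on which $G_0$ acts continuously. This is the Picard–Manin construction (cf. [BFJ08], [Can11]), applied to $\overline F$.

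Let $Q=\{\alpha\in\mathcal H:\alpha^2\ge0,\ \alpha\cdot H>0\}$. Its rays with $\alpha^2>0$ form a hyperbolic space $\mathbb H$, whose boundary consists of the isotropic rays. For $\alpha,\alpha'\in Q$ with $\alpha\cdot H=\alpha'\cdot H=1$, we have
$$\|\alpha-\alpha'\|^2\le 2\,\alpha\cdot\alpha'. \tag{2.1}$$
For nef $D,D'\in N$ with $D'^2>0$, Siu's inequality reads
$$D\le \frac{2\,D\cdot D'}{D'^2}\,D'. \tag{2.2}$$
Note that $H\cdot H_j=d^{-j}a_j$. Hence, if $\lambda_1<d$, there are constants $\rho<1$ and $c_0$ such that
$$H_{n+j}\le c_0\rho^{j}H_n\qquad(n\in\mathbb Z,\ j\ge0). \tag{2.3}$$

A *nef form* is a linear form $\gamma$ on $N$ that is non-negative on effective classes and equals $1$ on $H$. On each model $Y$ dominating $X$ it is represented by a nef class $\gamma_Y$. These classes have bounded norm, so they converge to a vector of $Q$, which we identify with $\gamma$. We set
$$\operatorname{can}_\gamma(L)=\sup\{\gamma\cdot K_Y : Y\text{ is a model in }L\}.$$

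**2.2 (Limits of curves).** Let $\mathcal V$ be the set of real valuations of $\overline F$ that restrict on $F$ to a positive multiple of a divisorial valuation. For $w\in\mathcal V$, let $C_w(Y)$ be its centre on a model $Y$. Let $\delta(w)\le d$ be the residue degree of $F_1/F$ at $w$.

If $C_w(X)$ is a curve, the projection formula gives a linear form on $N$,
$$\deg_wD=\frac{\deg\big(D|_{C_w(Y)}\big)}{[k(C_w(Y)):k(C_w(X))]},$$
where $Y$ carries $D$ and dominates $X$. If $C_{\sigma w}(X)$ is a curve too, then $f$ maps it onto $C_w(X)$ with degree $\delta(w)$, and
$$\deg_{\sigma w}(\sigma D)=\delta(w)\deg_wD. \tag{2.4}$$

Let $\mathcal U$ be the set of ultrafilters $\omega$ on $\mathcal V$ with the following property: for each proper closed $Z\subset X$, the centre $C_w(X)$ is a curve not contained in $Z$ for $\omega$-almost all $w$. The same then holds on every model. So $\mathcal U$ is a closed $\sigma$-invariant subset of the Stone–Čech compactification of the discrete set $\mathcal V$. For $\omega\in\mathcal U$ put
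$$\delta(\omega)=\lim_\omega\delta(w),\qquad \gamma_\omega\cdot D=\lim_\omega\frac{\deg_wD}{\deg_wH}.$$
The last limit is finite, because $tH\pm D$ is effective for large $t$. Thus $\gamma_\omega$ is a nef form. The map $\omega\mapsto\gamma_\omega$ is weakly continuous, hence Borel. By (2.4),
$$\gamma_{\sigma\omega}\cdot\sigma D=\frac{\gamma_\omega\cdot D}{\gamma_\omega\cdot H_1},\qquad \delta(\omega)\,(\gamma_\omega\cdot H_1)=\lim_\omega\frac{\deg_{\sigma w}H}{\deg_wH}. \tag{2.5}$$

**Lemma 2.3.** *Suppose that $\sigma^n$, $n\ge1$, preserves an $\overline F$-line or a non-zero finite-dimensional $k$-subspace of $\Omega$ or of its dual. Then $f$ preserves a web.*

*Proof.* Taking an eigenvector, we may assume that $\sigma^n$ preserves a line in $\Omega$. It is spanned by $\mathrm dy-a\,\mathrm dx$ for a suitable transcendence basis $x,y$ of $F$. Invariance gives $\sigma^na\in F(a)$. Hence $F(a)$ is the function field of a cover that preserves this foliation. ∎

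**Definition 2.4.** A field $L$ is *small* if no model in $L$ is of general type. It is *Jordan* if every model in $L$ is birational to $\mathbb P^2$, a K3 surface or an Enriques surface.

**Lemma 2.5.** *To each small field $L$ that is not Jordan one can attach an $\overline F$-line or a two-dimensional $k$-subspace of $\Omega$, equivariantly under $\operatorname{Aut}(\overline F/k)$. In particular, if $f$ preserves no web, then every small field with $\sigma L=L$ is Jordan.*

*Proof.* Suppose that some model in $L$ has Kodaira dimension one. Then so does every model in $L$ dominating it. The ratios of pluricanonical forms on these models generate a field of transcendence degree one, whose differentials span a line.

Otherwise, by the Enriques classification, some model in $L$ is irregular. Consider the $k$-space of all regular $1$-forms on models in $L$. If it spans a line, take that line. If it spans $\Omega$, then all sufficiently large models in $L$ are birational to abelian surfaces, and the space has dimension two over $k$. ∎

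Write $\Gamma^e$ for the subgroup generated by the $e$-th powers in a group $\Gamma$.

**Lemma 2.6.** *There is an absolute constant $e$ such that, for every finite group $\Gamma$ of $k$-automorphisms of a Jordan field, $\Gamma^e$ is abelian, generated by two elements, and of index at most $e^3$. Consequently, if $L'/L$ is Galois and $L'$ is Jordan, then $\Gamma=\operatorname{Gal}(L'/L)$ is topologically finitely generated, and the closure of $\Gamma^e$ is open and abelian.*

*Proof.* A finite subgroup of the plane Cremona group has a normal abelian subgroup of rank at most two whose index divides an absolute constant [Ser09, Theorem 5.3]. Finite automorphism groups of K3 surfaces, and hence of Enriques surfaces, have bounded order [Kon99]. Let $e$ be divisible by that constant and by all these orders. The last assertion follows by passing to the inverse limit. ∎

**Lemma 2.7.** *Let $L\supset F$, and let $\gamma$ be a nef form fixed by $\operatorname{Gal}(\overline F/L)$ with $\operatorname{can}_\gamma(L)=0$. Let $L^\gamma$ be the Galois closure over $L$ of the compositum of all finite extensions $L'/L$ with $\operatorname{can}_\gamma(L')=0$. Then $L^\gamma$ is small.*

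*Proof.* Suppose that $Y$ is a model of general type in $L^\gamma$, and fix $\varepsilon>0$ with $K_Y\ge\varepsilon H$. Then $k(Y)$ lies in the Galois closure of the compositum of finitely many extensions $L(b_i)$ with $\operatorname{can}_\gamma(L(b_i))=0$. Let $m_i$ be their degrees.

Given $\eta>0$, choose a model $Z$ in $L$ dominating $X$ with $\gamma\cdot K_Z>-\eta$. Enlarging $Z$, we may assume that:

- $[k(Z)(b_i):k(Z)]=m_i$ for all $i$;
- $k(Y)$ lies in the Galois closure $L''$ of $k(Z)(b_1,b_2,\dots)$ over $k(Z)$;
- the branch divisor $B$ of $L''$ on $Z$ has simple normal crossings.

Let $p_i\colon Z_i\to Z$ be the normalisation in $k(Z)(b_i)$. Denote its reduced ramification and branch divisors by $R_i$ and $B_i$. The surface $Z_i$ has cyclic quotient singularities, at which $R_i$ is contained in the toric boundary. Hence the pullback of $R_i$ to the minimal resolution $Y_i$ has coefficients at most one. The Jacobian of $Y_i\to Z$ vanishes on every component of this pullback. Thus $R_i\le K_{Y_i}-K_Z$, and $\gamma\cdot R_i<\eta$.

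The $m_i$ embeddings of $k(Z_i)$ over $k(Z)$ extend to elements of $\operatorname{Gal}(\overline F/L)$, which fix $\gamma$. The corresponding conjugates of $R_i$ add up to $p_{i*}R_i\ge B_i$. So $\gamma\cdot B_i<m_i\eta$.

Finally, take a model with function field $L''$ dominating $Y$ and $Z$, and push its canonical class down to $Z$. This gives $K_Z+B\ge\varepsilon H$. Since $B\le\sum B_i$ and $\gamma\cdot K_Z\le0$, we get $\varepsilon\le\eta\sum m_i$. This is absurd for small $\eta$. ∎

We need the following two theorems. It is essential that $D$ is arbitrary in the first one.

**Theorem 2.8** (cf. [Dem11, §2], [Dem20, §9]). *Let $Y$ be a smooth projective surface and $D$ a $\mathbb Q$-divisor such that $K_Y-D$ is big. Then*
$$H^0\big(Y,\,E^{GG}_{r,l}\Omega_Y\otimes\mathcal O_Y(-tD)\big)\ne0$$
*for some $r,l\ge1$ and $t>0$. Here $E^{GG}_{r,l}$ denotes Green–Griffiths jet differentials of order $r$ and weight $l$.*

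**Theorem 2.9** (cf. [FP11, Theorem A and §4]). *If $\deg f\ge2$ and $f$ preserves a foliation, then $f$ is virtually fibred, or some cover of $f$ is a surjective self-morphism of an abelian surface or of $\mathbb G_m^2$.*

## 3. Criteria for an invariant web

In this section we assume that $\lambda_1<\lambda_2$.

Let $M$ be the union of all finite extensions $L/F_\infty$ such that $\sigma^nL=L$ for some $n\ge1$. It is a field, and $\sigma M=M$. In difference algebra it is called the *core* of $\overline F/F_\infty$.

**Theorem 3.1.** *The map $f$ preserves a web in each of the following cases.*

1. *The Galois closure $\widehat F$ of $F_\infty/F$ is small.*
2. *Some irreducible closed subset $W\subsetneq J_r(X)$ dominating $X$ is periodic under the map induced by $f$.*
3. *There are $\beta\in Q$ with $\beta^2>0$ and $h\in G_0\setminus G_1$ such that $h\beta=\beta$ and $hM=M$, and the stabiliser of $\beta$ in $\mathcal G$ contains $G_\infty$ and is normalised by $\sigma$.*

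Case (3) is in the spirit of Levin's theorem on symmetries of Julia sets [Lev90]. We first describe $M$.

**Lemma 3.2.** *Every finitely generated subfield of $M$ lies in a field $F'\subset M$ that is finite over some $F_j$, $j\geq0$, and satisfies $\sigma^nF'\subset F'$ for some $n\ge1$. The field $M$ is small. It has no non-trivial $\sigma$-periodic finite extension.*

*Proof.* Let $F_\infty(b)$ be $\sigma^n$-stable. For large $j$ we have $\sigma^nb\in F_j(b)$, and we take $F'=F_j(b)$. A surface with function field $F'$ has a rational self-map of degree $d^n>1$, so it is not of general type.

If $M(b)$ is $\sigma^n$-stable, then $\sigma^nb\in L(b)$ for some $\sigma$-stable finite extension $L/F_\infty$. Comparing degrees gives $\sigma^nL(b)=L(b)$, so $b\in M$. ∎

For $w\in\mathcal V$, let $\epsilon_w(L)$ be the infimum of the positive values of $w$ on $L$. For a divisorial valuation $v$ of $F$ with value group $\mathbb Z$, let $\mu_v$ be the $G_0$-invariant probability measure on its extensions to $\overline F$.

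In this section, "a.e." means "$\mu_v$-almost everywhere, for every $v$". Up to rescaling the valuations, this notion does not change if $F$ is replaced by a finite extension. It is therefore invariant under $\mathcal G$ and $\sigma$.

**Lemma 3.3.**

1. *For each $v$ there is a constant $c_v$ such that, for all $h\in\mathcal G$ and $n\in\mathbb Z$,*
$$\int\big(\epsilon_w(hF_n)-\epsilon_w(hF_\infty)\big)\,d\mu_v\le c_v\,(hH_n\cdot H).$$
2. *The set $\Sigma$ of curves $E\subset X$ such that $\epsilon_w(F_\infty)<1$ for $\mu_E$-almost all $w$ is finite.*

*Proof.* For an effective divisor $D$ on a model, the projection formula gives
$$\sum_{E\subset X}(H\cdot E)\int w(D)\,d\mu_E=D\cdot H. \tag{3.1}$$
Apply this on a birational model of $X$ on which $v$ is a curve, and bound its polarisation by a multiple of $H$. We obtain
$$\int w(D)\,d\mu_v\le c_v'\,(D\cdot H)\qquad\text{for } D \text{ effective and nef}. \tag{3.2}$$

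Choose $B\in|tH|$ such that the normalisation of $X$ in $F_1$ is étale outside $B$, and put $B_j=\sigma^{-j}B$. If $w(B_j)=0$, then $F_{j+1}/F_j$ is unramified at $w$. Otherwise $\epsilon_w(F_j)\le w(B_j)$. In both cases,
$$\epsilon_w(F_j)-\epsilon_w(F_{j+1})\le w(B_j).$$
Translate by $h$ and sum over $j\ge n$. Then (3.2) and (2.3) give (1).

If $\epsilon_w(F)=1>\epsilon_w(F_\infty)$, then $\epsilon_w(F_\infty)\le1/2$. So (3.1) gives $\frac12\sum_{E\in\Sigma}H\cdot E\le\sum_{j\ge0}B_j\cdot H<\infty$. ∎

**Lemma 3.4.** *A field $L$ is contained in $M$ if and only if $\epsilon_w(LF_\infty)=\epsilon_w(F_\infty)$ a.e.*

*Proof.* Let $F'\supset F_j$ and $n$ be as in Lemma 3.2. Choose an ample effective divisor $B'$ on $X_j$ outside which the normalisation in $F'$ is étale. By (3.2) and (2.3), $w(\sigma^{-ni}B')\to0$ a.e. as $i\to\infty$. If $\epsilon_w(F_\infty)>0$, these numbers vanish for large $i$, and then $\sigma^{-ni}F'\supset F'$ is unramified over $F_{j+ni}$ at $w$. Hence $\epsilon_w(M)=\epsilon_w(F_\infty)$ a.e.

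Conversely, assume the equality for $L$, and let $b\in L$. For all large $n$, the field $F(\sigma^nb)$ has degree $[F_\infty(b):F_\infty]$ over $F$ and is linearly disjoint from $F_\infty$. So the restrictions of a $\mu_E$-random valuation to these two fields are independent.

Suppose that $F(\sigma^nb)$ is ramified over a curve $E\notin\Sigma$. Then, with positive probability, $\epsilon_w(F(\sigma^nb))<1=\epsilon_w(F_\infty)$. This contradicts the hypothesis, translated by $\sigma^n$.

By purity, the fields $F(\sigma^nb)$ thus come from étale covers of fixed degree of the complement of $\Sigma$. There are finitely many such covers. So two of the fields coincide, and $F_\infty(b)$ is $\sigma$-periodic. ∎

We turn to Theorem 3.1. In each case we suppose that $f$ preserves no web, and reach a contradiction.

*Proof of Theorem 3.1(1).* The increasing union $L=\bigcup_{n\ge0}\sigma^n\widehat F$ is small, $\sigma$-stable, and Galois over every $F_n$. By Lemma 2.5 it is Jordan. By Lemma 2.6, $L/F_\infty$ has finitely many subextensions of each degree. These are permuted by $\sigma$, so $L\subset M$. Since $L/F$ is Galois, Lemma 3.4 shows that it is unramified over every curve outside $\Sigma$.

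Let $F'$ be the fixed field of $\operatorname{Gal}(L/F)^e$. It is finite over $F$, and $L/F'$ is infinite and abelian. Also $\sigma F'\subset F'$, because $\sigma F'$ is the fixed field of the larger group $\operatorname{Gal}(L/F_{-1})^e$.

Let $P=F'^*/k^*$, a free abelian group. By Kummer theory,
$$T=\{u\otimes\tfrac1l : u^{1/l}\in L\}\subset P\otimes\mathbb Q/\mathbb Z$$
is an infinite subgroup, and $\sigma T\subset T$. A model with function field $F'$ has irregularity zero. It therefore has a dense open subset $U$ with $\operatorname{Pic}U=0$ over which $L$ is unramified. Then $T\subset(\mathcal O(U)^*/k^*)\otimes\mathbb Q/\mathbb Z$, and $\mathcal O(U)^*/k^*$ has finite rank.

Choose a saturated subgroup $\Lambda\subset P$ of minimal finite rank such that $lT\subset\Lambda\otimes\mathbb Q/\mathbb Z$ for some $l\ge1$. It is non-zero, since $T$ has unbounded exponent. Put $\Lambda'=\{u\in\Lambda:\sigma u\in\Lambda\}$. The injection $\Lambda/\Lambda'\to P/\Lambda$ of free groups induced by $\sigma$ has finite kernel after tensoring with $\mathbb Q/\mathbb Z$. This kernel contains the image of $lT$. By minimality, $\Lambda'=\Lambda$.

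Hence $\sigma$ preserves the $k$-span of the forms $\mathrm du/u$ with $u\in\Lambda$, and Lemma 2.3 gives a web. ∎

*Proof of Theorem 3.1(2).* The algebraic closure of $F$ in $k(W)$ defines a cover of $f$. Passing to it, we may assume that the general fibre $W_x$ is irreducible and is mapped onto $W_{f(x)}$ by the $r$-jet of $f$. Replacing $W$ by a projection, we may also assume that $W$ dominates $J_{r-1}(X)$. If $r=1$, then $W$ is an invariant foliation. So let $r\ge2$.

**Step 1. An invariant projective connection.** This step follows Lie's classical analysis of transformation groups of the plane.

Let $\mathbf D$ be the group of $r$-jets of automorphisms of $(\mathbb A^2,0)$, acting on $J=J_r(\mathbb A^2)_0$. Transporting the general $W_x$ by all local coordinates gives an irreducible $\mathbf D$-stable family of subvarieties of $J$. A non-constant $\mathbf D$-invariant rational function on this family would give a non-constant $f$-invariant function on $X$, hence a web. So the family has a dense orbit, by Rosenlicht's theorem. In suitable coordinates, the general $W_x$ is thus a fixed subvariety $W_0\subset J$.

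Let $S\subset\mathbf D$ be the stabiliser of $W_0$. If the identity component of $S$ fixed a tangent line, the finite $S$-orbit of this line would define an invariant web. Hence the image of $S$ in $\mathrm{GL}_2$ contains $\mathrm{SL}_2$.

The vector fields with homogeneous coefficients of degree $j$ form a sum $\mathfrak h_j\oplus\mathfrak e_j$ of two non-isomorphic irreducible $\mathrm{SL}_2$-modules. Here $\mathfrak h_j$ consists of the divergence-free fields, and $\mathfrak e_j$ of the multiples of the Euler field. The leading terms of degree $j$ of elements of $\operatorname{Lie}S$ form a submodule $\mathfrak s_j$.

Suppose that $\mathfrak h_2\subset\mathfrak s_2$. Since $[\mathfrak h_2,\mathfrak h_j]=\mathfrak h_{j+1}$, we get $\mathfrak h_r\subset\mathfrak s_r$. So $S$ contains the group of maps $(x,y)\mapsto(x,y+tx^r)$. Its general orbits are the fibres of $J\to J_{r-1}(\mathbb A^2)_0$. This forces $W_0=J$, which is false. Therefore $\mathfrak s_2\subset\mathfrak e_2$.

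A projective connection at the origin is an equation $y''=P(y')$ with $\deg P\le3$. These form an affine space modelled on $\mathfrak h_2$. A jet tangent to the identity acts on it by translation by the $\mathfrak h_2$-component of its quadratic term. So $S$ acts through its image in $\mathrm{GL}_2$. This image is reductive and contains $\mathrm{SL}_2$, so there is exactly one fixed point. We obtain an $f$-invariant algebraic projective connection on a dense open subset $U\subset X$.

The curvature of this connection is a section of $\Omega_U\otimes K_U$. It vanishes exactly when the connection is locally isomorphic to $y''=0$ (Liouville, Cartan; cf. [Car24]). A non-zero curvature would define an invariant foliation. Hence $U(\mathbb C)$ has a flat projective structure preserved by $f$.

**Step 2. Linearisation.** Since $\lambda_2>\lambda_1$, there is a repelling periodic point $o\in U(\mathbb C)$, by [Gue05, Theorem 3.1] and [DNT15, Theorem 1.1]. Replacing $f$ by an iterate, we may assume that $o$ is fixed.

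In a projective chart $z$ centred at $o$, the map $f$ is a projective transformation with a repelling fixed point. We may therefore choose $z$ so that $f$ becomes a linear map $\Theta$. The formula $\Psi=f^n\circ\Psi\circ\Theta^{-n}$ extends $\Psi=z^{-1}$ to a meromorphic map $\mathbb C^2\dashrightarrow X$.

Extend $z$ to the developing map $\widetilde U\to\mathbb P^2$ of the universal cover of $U(\mathbb C)$. On the connected dense open set $z^{-1}(\mathbb C^2)$, the map $\Psi\circ z$ is the projection to $U$. Thus $\Psi\circ\phi=\Psi$ for every holonomy element $\phi\in\mathrm{PGL}_3(\mathbb C)$.

If $\phi$ moved the line at infinity, then $\Psi$ would extend to $\mathbb P^2$ minus a point, and would be rational. The relation $\Psi\circ\Theta=f\circ\Psi$ would then give $\deg f=1$. So every $\phi$ is affine.

Near $o$, one branch of $f^{-n}$ is $\Psi\circ\Theta^{-n}\circ z$. All other branches are obtained by continuation along loops in $U$, so they have the form $\Psi\circ\Theta^{-n}\circ\phi\circ z$. As functions of $z$, they are all meromorphic on $\mathbb C^2$.

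Hence a surface whose function field is the Galois closure of $F_n/F$ receives a non-degenerate meromorphic map from $\mathbb C^2$. It is not of general type, by [KO75]. So $\widehat F$ is small, and case (1) applies. ∎

*Proof of Theorem 3.1(3).* Let
$$A=\{a\in\mathcal G: aM=M,\ a\beta=\beta\}.$$
This group is normalised by $\sigma$. It fixes a point of $\mathbb H$, so $aH\cdot H$ is bounded for $a\in A$.

**Step 1.** *There is $c\ge0$ such that $AG_cA\cap G_0\subset AG_1$.*

Otherwise there are elements
$$g_c=b_cu_cb'_c\in G_0\setminus AG_1,\qquad b_c,b_c'\in A,\quad u_c\in G_c,$$
for all $c$. The set $G_0\setminus AG_1$ is compact, so a subsequence converges to one of its elements $g$. We show that $g\in A$, which is a contradiction.

The $u_c$ accumulate only in $G_\infty$. Therefore $g_c\beta\cdot\beta=u_c\beta\cdot\beta$ tends to $\beta^2$, and $g\beta=\beta$.

Since $b_c$ and $b_c'$ preserve $M$, Lemma 3.4 gives
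$$\epsilon_w(g_cF_\infty)=\epsilon_w(b_cu_cF_\infty),\qquad \epsilon_w(F_\infty)=\epsilon_w(b_cF_\infty)\qquad\text{a.e.}$$
The automorphisms $b_cu_c$ and $b_c$ agree on $F_c$. By Lemma 3.3(1) and (2.3), for each $v$,
$$\int\big|\epsilon_w(g_cF_\infty)-\epsilon_w(F_\infty)\big|\,d\mu_v\le2c_v\,(b_cH_c\cdot H)\le 2c_vc_0\rho^c\,(b_cH\cdot H)\longrightarrow0 .$$
For fixed $n$, the automorphisms $g_c$ and $g$ eventually agree on $F_n$. The same lemma then bounds $\int|\epsilon_w(g_cF_\infty)-\epsilon_w(gF_\infty)|\,d\mu_v$ by $O(\rho^n)$. Hence
$$\epsilon_w(gM)=\epsilon_w(gF_\infty)=\epsilon_w(F_\infty)\qquad\text{a.e.}$$
Where this number is positive, $gM$ and $F_\infty$ have the same discrete value group. By Abhyankar's lemma, so does their compositum. Lemma 3.4 gives $gM\subset M$. As $M/F$ is algebraic and $g$ fixes $F$, we get $gM=M$. Thus $g\in A$.

**Step 2.** *We have $G_cA\subset AG_0$.*

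Conjugate Step 1 by $\sigma^n$ and use $G_c\subset G_{c-n}$. This gives
$$AG_cA\cap G_{-n}\subset AG_{1-n}\qquad(n\ge0).$$
An element of $AG_cA$ lies in some $G_{-n}$. Multiplying it on the left by elements of $A$, we move it successively into $G_{1-n},\dots,G_0$.

**Step 3.** *The compositum $L$ of the fields $\tau F$, $\tau\in A^e$, is finite over $F$.*

For $n\ge 0$ put $A_n=A\cap G_{-n}$. Let $L_n\subset M$ be the compositum of the fields $aF$, $a\in A_n$. It is finite over $F_{-n}$, and by Step 2 it is preserved by $G_c$. So $G_c$ and $A_n$ generate a finite group $\Gamma_n\subset\operatorname{Aut}(L_n/F_{-n})$.

The field $M$ is Jordan, by Lemmas 3.2 and 2.5. By Lemma 2.6, the preimage of $\Gamma_n^e$ in $G_c$ has index at most $e^3$ and commutes on $L_n$ with $A_n^e$. It fixes $F$ pointwise. Hence it fixes $\tau F$ pointwise for each $\tau\in A_n^e$. Letting $n\to\infty$, we get $[LF_c:F_c]\le e^3$.

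**Step 4. An invariant space of vector fields.**

Since $\sigma$ normalises $A^e$, we have $\sigma L\subset L$. The $\sigma$-conjugates of $h$ show that $[A_n:A_{n-1}]\ge2$. So $A_n^e$ induces at least $2^n/e^3$ embeddings of $F$, and the image of $A^e$ in $\operatorname{Aut}(L/k)$ is infinite. It consists of birational maps of bounded degree, because $A$ fixes $\beta$.

By Weil's regularisation theorem [Wei55], this image lies in an algebraic group of automorphisms of a model $Y$ with $k(Y)=L$. Let $\mathfrak t\ne0$ be the Lie algebra of its Zariski closure, viewed as a space of derivations of $\overline F$.

The group $A^e$ also acts on $\sigma Y$, with Lie algebra $\sigma\mathfrak t$, and the map $Y\dashrightarrow\sigma Y$ is equivariant. The closure of $A^e$ in $\operatorname{Aut}(Y)\times\operatorname{Aut}(\sigma Y)$ preserves the graph of this map. It also surjects onto the closure in each factor. Hence $\sigma\mathfrak t=\mathfrak t$, and Lemma 2.3 gives a web. ∎

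## 4. Invariant measures; proofs of Theorems 1.1 and 1.5 and Corollary 1.3

Both theorems of the introduction will follow from the next one.

**Theorem 4.1.** *Assume that $\lambda_1<\lambda_2$ and that $f$ preserves no web. Let $m$ be a $\sigma$-invariant Borel probability measure on $\mathcal U$. Suppose that there is $g_0$ such that, for $m$-almost every $\omega$, the curve $C_w(X)$ has geometric genus at most $g_0$ for $\omega$-almost all $w$. Then $\delta(\omega)=1$ almost everywhere, and*
$$\int\log(\gamma_\omega\cdot H_1)\,dm=-\log\lambda_1 .$$

**Remark 4.2.** A finite invariant measure for a self-map of a countable set is carried by periodic points. So an object that depends equivariantly and measurably on $\omega$, and ranges over a countable set, is periodic for almost every $\omega$. We refer to this as *recurrence*. The objects used below are defined by countably many Borel conditions on $\omega$, since $k$ is countable.

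**Lemma 4.3.** *Let $m$ be a $\sigma$-invariant Borel probability measure on $\mathcal U$. For almost every $\omega$, the form $\gamma=\gamma_\omega$ satisfies one of the following.*

- (a) *There is $\beta\in Q$ with $\beta^2>0$ whose stabiliser in $\mathcal G$ is normalised by $\sigma$ and contains both $G_\infty$ and the stabiliser of $\gamma$. Moreover, $\log(\gamma\cdot H_n)=-n\log\lambda_1+O(1)$, uniformly in $\omega$ and $n\ge 0$.*
- (b) *$\gamma$ is an isotropic eigenvector of $\sigma$, and it is fixed by $G_0$.*

*Proof.* Suppose first that $\sigma$ has bounded orbits in $\mathbb H$, that is, $a_n=O(d^{n/2})$. Then $\lambda_1=\sqrt d$. By (2.2), each of $d^{n/2}H_n$ and $H$ is bounded by a fixed multiple of the other.

Each element of $\mathcal G$ fixes some $H_n$. So the group generated by $\mathcal G$ and $\sigma$ has a bounded orbit, and it fixes the circumcentre of that orbit. This gives (a).

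Suppose now that the orbits are unbounded. Then $\mathbb H$ carries no $\sigma$-invariant probability measure, since a ball of measure greater than $1/2$ would meet all its translates. By (2.5), the law of the ray of $\gamma_\omega$ is invariant. Hence it is carried by the boundary.

Three distinct isotropic rays determine equivariantly the point
$$(\gamma_2\cdot\gamma_3)\gamma_1+(\gamma_1\cdot\gamma_3)\gamma_2+(\gamma_1\cdot\gamma_2)\gamma_3$$
of $\mathbb H$. Considering the third power of the law, we see that the law is carried by at most two rays. If $\sigma$ exchanged them, it would fix a point of the geodesic joining them. Thus $\gamma^2=0$ and $\sigma\gamma=t\gamma$ for some $t>0$.

If $t\ge\sqrt d$, then $\gamma\cdot\sigma^nH/a_n\le d^{n/2}/a_n$, and the right side has lower limit zero. By (2.1), $\gamma$ is a limit of classes $\sigma^nH/a_n$ with $n\geq 0$. These are fixed by $G_0$, so (b) holds.

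If $t<\sqrt d$, then $\sigma$ is loxodromic with repelling point $\gamma$, and $\lambda_1=d/t$. The attracting point $\theta=\lim\sigma^nH/a_n$ is fixed by $\mathcal G$. The class $\gamma=\lim H_n/(H_n\cdot H)$ is fixed by $G_\infty$, and $\gamma\cdot H_n=\lambda_1^{-n}$. So (a) holds with $\beta=\gamma+\theta$. ∎

*Proof of Theorem 4.1.* Each step below holds for almost every $\omega$. We write $\gamma=\gamma_\omega$.

**Step 1.** *The curves satisfy no differential equation.*

Let $W_r(\omega)$ be the smallest closed subset of $J_r(X)$ that contains the jets of $C_w(X)$ for $\omega$-almost all $w$. It is irreducible and dominates $X$, and $f$ maps $W_r(\sigma\omega)$ dominantly onto $W_r(\omega)$. By recurrence and Theorem 3.1(2), $W_r(\omega)=J_r(X)$ for all $r$.

In particular $\lim_\omega\deg_wH=\infty$, because curves of bounded degree move in a family of bounded dimension.

**Step 2.** Say that a model $Y$ dominating $X$ has *negligible genus* if
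$$\lim_\omega\frac{g(C_w(Y))}{\deg_wH}=0,$$
where $g$ denotes geometric genus. *In this case $\gamma\cdot K_Y\le0$.* (This is the inequality predicted by Vojta's conjecture over function fields.)

Suppose not. Choose a $\mathbb Q$-divisor $D$ with $K_Y-D$ ample and $\gamma\cdot D>0$, and take a non-zero jet differential $s$ as in Theorem 2.8.

Let $\widetilde C$ be the normalisation of $C_w(Y)$. The bundle $E^{GG}_{r,l}\Omega_{\widetilde C}(-tD)$ has a filtration whose quotients have the form $K_{\widetilde C}^{\otimes j}(-tD)$ with $1\le j\le l$. For $\omega$-almost all $w$, they all have negative degree. So $s$ vanishes on every jet of $\widetilde C$. As $Y\to X$ is generically étale, this contradicts Step 1.

**Step 3.** *Every model in $M$ dominating $X$ has negligible genus, and $\operatorname{can}_\gamma(M)=0$.*

By Riemann–Hurwitz, the quantity
$$\chi_w(Y)=\frac{2g(C_w(Y))-2}{[k(C_w(Y)):k(C_w(X))]}$$
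does not decrease when $k(Y)$ is enlarged. Let $k(Y)\subset F'$, with $F'$, $j$, $n$ and $B'$ as in the proof of Lemma 3.4. Apply Riemann–Hurwitz to the curve defined by $w$ in $\sigma^{-ni}F'$, over $C_w(X_{j+ni})$. For fixed $i$ and $\omega$-almost all $w$, we get
$$\chi_w(Y)\le2g_0+\deg_w(\sigma^{-ni}B').$$
Divide by $\deg_wH$ and take the limit along $\omega$. By (2.3), the right side becomes $O(\rho^{ni})$. Since $i$ is arbitrary, $Y$ has negligible genus.

Step 2 now gives $\operatorname{can}_\gamma(M)\le0$. Equality holds because $\gamma\cdot K_{X_n}\to0$, by (2.3).

**Step 4.** *The form $\gamma$ is fixed by $\operatorname{Gal}(\overline F/M)$.*

This is a form of Mautner's phenomenon. The compact group $G_\infty$ acts on $\mathcal H$ by isometries fixing $H$. For a finite Galois extension $L/F_\infty$, let $\mathcal H_L$ be the closed sum of the irreducible subrepresentations with kernel $\operatorname{Gal}(\overline F/L)$. Then $\mathcal H$ is the orthogonal sum of the $\mathcal H_L$, and $\sigma\mathcal H_L=\mathcal H_{\sigma L}$.

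Write $\gamma=\sum\gamma_L$. For $L\ne F_\infty$, the numbers $-\gamma_L^2=\|\gamma_L\|^2$ are summable. For each $i$, consider the finite set of those $L\neq F_\infty$ at which one of the $i$ largest positive values is attained. This set depends equivariantly on $\omega$, since $\sigma$ multiplies the intersection form by a constant. By recurrence it is periodic. Hence $L\subset M$ whenever $\gamma_L\ne0$.

**Step 5.** *The field $M$ has no non-trivial finite extension $L$ with $\operatorname{can}_\gamma(L)=0$.*

By Steps 3 and 4 and Lemma 2.7, the field $M^\gamma$ is small. It depends equivariantly on $\omega$. By Lemma 2.5, recurrence and Lemma 2.3, it is Jordan.

By Lemma 2.6, $M^\gamma/M$ has finitely many subextensions of each degree. By recurrence they are all periodic, and by Lemma 3.2 they are trivial. So $M^\gamma=M$.

**Step 6.** *Case (b) of Lemma 4.3 does not occur.*

Assume (b). By Step 3, $\operatorname{can}_\gamma(F)\le0$. If equality holds, then $\operatorname{can}_\gamma(F_n)=0$ for all $n\ge0$. So $\widehat F\subset F^\gamma$ is small by Lemma 2.7, and Theorem 3.1(1) gives a web.

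Thus $\operatorname{can}_\gamma(F)=-\eta<0$. Since $\gamma$ is fixed by $G_0$, it is the limit of the $\gamma_Y$ over the models $Y$ with $k(Y)=F$. Given $s\ge1$, choose such a model dominating $X$ with $s\gamma_Y^2\le1$.

We use the theorem of Miyaoka and Mori [Kol96, II.5.8]. It states that, for a nef class $D$ and a curve $Z\subset Y$ with $K_Y\cdot Z<0$, every point of $Z$ lies on a rational curve $\ell$ with
$$D\cdot\ell\le\frac{4\,D\cdot Z}{-K_Y\cdot Z}.$$
Take $D=H+s\gamma_Y$, and let $Z$ be a general very ample curve whose ray is close to that of $\gamma_Y$. We obtain a rational curve $\ell_s$ with
$$H\cdot\ell_s+s\,(\gamma\cdot\ell_s)\le9/\eta .$$
Only finitely many negative curves on $Y$ satisfy this bound. Choosing the point outside them, we may assume that $\ell_s$ is nef. In particular $H\cdot\ell_s\ge1$.

By (2.1), $\ell_s/(H\cdot\ell_s)\to\gamma$. So the integers $\ell_s\cdot\ell_{s'}$ tend to zero, and they vanish for all large $s$ and $s'$. For large $s$, it follows that $\ell_s^2=0$ and that $\ell_s$ is proportional to $\gamma$. Then $K_Y\cdot\ell_s<0$, so $\ell_s$ is a fibre of a $\mathbb P^1$-fibration. Since $\sigma\ell_s$ is proportional to $\ell_s$, the map $f$ preserves this fibration. This is a contradiction.

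**Step 7. Conclusion.**

We are in case (a) of Lemma 4.3. By (2.5) and the invariance of $m$,
$$\int\log(\gamma_\omega\cdot H_1)\,dm=\frac1n\int\log(\gamma_\omega\cdot H_n)\,dm\longrightarrow-\log\lambda_1 .$$

Suppose that $\delta(\omega)\ge2$. For $\omega$-almost all $w$, the decomposition group of $w$ in $G_0$ then contains an element $h_w\notin G_1$. Put
$$h=\lim_\omega h_w\in G_0\setminus G_1 .$$
On any given model $Y$ we have $h=h_w$ for $\omega$-almost all $w$. Hence $h\gamma=\gamma$, and $C_w(hY)\cong C_w(Y)$ for $\omega$-almost all $w$.

Let $Y$ be a model in $M$ dominating $X$. Let $Y'$ dominate $Y$ and $hY$, with function field $k(Y)\,k(hY)$. For $\omega$-almost all $w$, the curve $C_w(Y')$ maps birationally onto its image in $C_w(Y)\times C_w(hY)$, and the two projections have bounded degree. By Step 3 and the Castelnuovo–Severi inequality, $Y'$ has negligible genus.

Steps 2 and 3 now give $\operatorname{can}_\gamma(M\cdot hM)=0$. By Step 5, $hM\subset M$, so $hM=M$. Since $h$ fixes $\gamma$, it fixes the class $\beta$ of Lemma 4.3(a). Theorem 3.1(3) gives a web, a contradiction. ∎

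We now turn to periodic curves. The map $f$ acts on divisorial valuations and contracts only finitely many curves. So all but finitely many periodic curves lie in cycles that consist of curves of $X$, and we consider only such cycles.

Given a curve $C$ in a cycle, its backward orbit in the cycle defines a valuation of $F_\infty$. We call any extension $w\in\mathcal V$ *adapted* to $C$. Then $C_w(X)=C$, and all the curves $C_{\sigma^nw}(X)$, $n\in\mathbb Z$, belong to the cycle.

**Lemma 4.4** (cf. [MW24], [Xie24] for the inequality used).

1. *If $\lambda_1>\lambda_2$, then $f$ has finitely many periodic curves.*
2. *If $\lambda_1<\lambda_2$, then for all but finitely many periodic curves the first return map has degree at least two. Such curves have geometric genus at most one.*

*Proof.* A big class $D\in N$ is effective. So $\deg_wD\ge0$ unless $C_w(X)$ is one of finitely many curves.

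For (1), choose $n$ with $a_{2n}>4d^na_n$, and put $D=d^nH_n+H_{-n}$. Then $D\cdot H=2a_n$ and $D^2\ge2a_{2n}$. By (2.2), $D-tH$ is big for some $t>2d^n$. Let $w$ be adapted to a curve of maximal degree in its cycle. By (2.4),
$$\deg_wH_n\le\deg_wH,\qquad \deg_wH_{-n}\le d^n\deg_wH .$$
So $\deg_w(D-tH)<0$, which leaves finitely many cycles.

For (2), choose $n$ such that $H-2H_n$ is big, using (2.3). Let $w$ be adapted to a curve of minimal degree in a cycle whose return map is birational. Then $\deg_wH_n\ge\deg_wH$. So $\deg_w(H-2H_n)<0$, which again leaves finitely many cycles. ∎

*Proof of Theorem 1.1.* Having infinitely many periodic curves is invariant under passing to a cover. Indeed, a power of $f'$ maps the finite set of divisorial valuations above a periodic curve of $f$ into itself. Conversely, all but finitely many periodic curves of $f'$ project to periodic curves of $f$.

Suppose that a cover $f'$ preserves a fibration, which we may take with irreducible general fibre. Let $d_1$ be the degree of $f'$ on the base and $d_2$ its degree on the fibres. By the product formula [DN11],
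$$\lambda_1(f')=\max(d_1,d_2),\qquad\lambda_2(f')=d_1d_2. \tag{4.1}$$
Since $\lambda_1\ne\lambda_2$, we have $d_1\ge2$. So the base map has infinitely many periodic points, and $f'$ has infinitely many periodic fibres.

Conversely, suppose that $f$ has infinitely many periodic curves. By Lemma 4.4, $\lambda_1<\lambda_2$, and there are infinitely many distinct cycles of curves of genus at most one. Let $n_i$ be the length of the $i$-th cycle, and let $w_i$ be adapted to one of its curves. Let $m$ be a cluster point of the averages of the Dirac masses at
$$\sigma^nw_i,\qquad 0\le n<i\,n_i .$$
It is a $\sigma$-invariant probability measure on $\mathcal U$, and it satisfies the genus hypothesis of Theorem 4.1.

The function $\log(\deg_{\sigma w}H/\deg_wH)$ is bounded once finitely many curves are discarded, and its sum along each cycle is zero. By (2.5),
$$\int\big(\log\delta(\omega)+\log(\gamma_\omega\cdot H_1)\big)\,dm=0 .$$
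If $f$ preserved no web, Theorem 4.1 would give $\lambda_1=1$. But $\lambda_1\ge\sqrt{\lambda_2}>1$. So $f$ preserves a web.

By Theorem 2.9, we may assume that $f$ is a surjective self-morphism of $S$, where $S$ is an abelian surface or $\mathbb G_m^2$. By Lemma 4.4(2), some closed periodic curve $C\subset S$ has a finite return map of degree at least two. Its normalisation has non-negative Euler characteristic, and it is neither $\mathbb P^1$ nor $\mathbb A^1$. So it is $\mathbb G_m$ or an elliptic curve. Hence $C$ is a translate of a one-dimensional subgroup $S'$, and an iterate of $f$ preserves the fibration $S\to S/S'$. ∎

*Proof of Theorem 1.5.* Let $w\in\mathcal V$ extend $\operatorname{ord}_C$, so that $C_{\sigma^{-j}w}(X)=f^j(C)$. These curves are distinct, and their genus is at most that of $C$. Let $m_n$ be the average of the Dirac masses at $\sigma^{-1}w,\dots,\sigma^{-n}w$. Every cluster point of $(m_n)$ satisfies the hypotheses of Theorem 4.1. Moreover,
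$$\frac1n\log\deg(f^n|_C)=\int\log\delta\;dm_n,\qquad \frac1n\log\frac{H\cdot C}{H\cdot f^n(C)}=\int\log\frac{\deg_{\sigma u}H}{\deg_uH}\,dm_n(u).$$
Both integrands are bounded along the orbit. By Theorem 4.1 and (2.5), the first expression tends to $0$ and the second to $-\log\lambda_1$. ∎

*Proof of Corollary 1.3.* In (1) we have $\lambda_1\ne\lambda_2$, and $f$ is not virtually fibred by (4.1). So Theorem 1.1 applies.

In (2) we may assume that the surface is normal. By [Can10], we may also assume that $\deg f\ge2$. By [JXZ23, Theorem 1.1 and Corollary 1.3], an iterate of $f$ satisfies one of the following:

- it has a non-constant invariant rational function;
- it descends, by a generically finite morphism, to a split map of $\mathbb P^1\times\mathbb P^1$;
- it lifts, by a generically finite morphism, to a $\mathbb P^1$-bundle over an elliptic curve;
- it is polarized;
- it lifts, by a generically finite morphism, to an abelian surface.

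In the first three cases $f$ is virtually fibred. In the fourth, $\lambda_2=\lambda_1^2>\lambda_1$, and Theorem 1.1 applies to a resolution.

It remains to treat an endomorphism of an abelian surface with $\lambda_1=\lambda_2\ge2$. Its linear part $f_0$ has tangent eigenvalues $\alpha_1,\alpha_2$ with $|\alpha_1|^2=\lambda_2$ and $|\alpha_2|=1$. So $\alpha_2$ is an algebraic unit and $\alpha_1$ is not. Let $P$ be the minimal polynomial of $\alpha_2$. Then $\ker P(f_0)$ is a one-dimensional $f_0$-invariant subgroup, and the quotient by it is an invariant fibration. ∎
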